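\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\bd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Harmonic measure and the spectrum of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the integral means spectrum of the exterior of the Mandelbrot set. Near every boundary point $c$ it is the spectrum of the Julia set of $z^2+c$, cut off from below by the line $t-1$. Globally it is the maximum of the spectra of all connected quadratic Julia sets. We find the asymptotics of this maximum as $t$ decreases to $-2$ and show that explicit polynomials of high degree exceed it. This disproves Jones's conjecture that quadratic Julia sets realize the universal spectrum.
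\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

The {\it Mandelbrot set} $M$ consists of the parameters $c$ for which the filled Julia set $K_c$ of $Q_c:z\mapsto z^2+c$ is connected. Its complement in the sphere is a conformal disk, so $\bd M$ carries a {\it harmonic measure}, the distribution of the landing point of a parameter ray with random angle. This measure is spread very unevenly. Zakeri \cite{Z} proved that the real slice $[-2,1/4]$ receives none of it, although the angles of the rays landing there form a set of Hausdorff dimension $1$. Tiozzo \cite{Ti} later expressed the dimension of the angles belonging to $[c,1/4]$ as an entropy. To pass from sets of angles to sets of parameters, \cite{Z} relies on distortion estimates of Makarov which hold for all conformal maps. One would like to know which distortion law the Riemann map of $M$ actually obeys, and whether it is the worst possible one.

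The standard way to record such a law is the following. Let $E\subset\CC$ be a full non-degenerate continuum, and let $\psi_E:\widehat\CC\sm\ov\DD\to\widehat\CC\sm E$ be a conformal isomorphism fixing $\infty$. For $t\in\RR$, $r>1$ and an open set $U\subset\CC$, put
$$
I_E(r,t;U):=\int_{\{\theta\in\RR/\ZZ\,:\,\psi_E(re^{2\pi i\theta})\in U\}}|\psi_E'(re^{2\pi i\theta})|^t\,d\theta
$$
and
\begin{equation}\label{eqn:beta}
\beta_E(t;U):=\limsup_{r\searrow1}\frac{\log I_E(r,t;U)}{-\log(r-1)}.
\end{equation}
The convex function $\beta_E(t):=\beta_E(t;\CC)$ is the {\it integral means spectrum} of the exterior of $E$. It is dual to the multifractal spectrum of harmonic measure, and it controls the distortion of Hausdorff dimension by $\psi_E$ (see \cite{Ma}, \cite{Po}). For $c\in M$ we abbreviate $\beta_{K_c}$ to $\beta_c$.

Our first result compares $M$ with the Julia sets at every point of its boundary.

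\begin{theorem}\label{A}
For every $c\in\bd M$ and every $t\in\RR$,
$$
\lim_{\ve\to0}\ \beta_M(t;D(c,\ve))=\max\{\beta_c(t),\,t-1\}.
$$
The same holds if the upper limit in \eqref{eqn:beta} is replaced by the lower limit.
\end{theorem}

The term $t-1$ is the contribution of the parabolic parameters, which are dense in $\bd M$. Geometric similarity between $M$ and $K_c$ was established by Tan Lei for Misiurewicz parameters \cite{Ta}, by Rivera-Letelier for critically non-recurrent ones \cite{RL}, and by Graczyk and \'Swi\c{a}tek at almost every point with respect to harmonic measure \cite{GS}. All of these results use expansion along the critical orbit. Theorem~\ref{A} makes no assumption on $c$, which may be parabolic, Cremer or infinitely renormalizable. The global form of the theorem is

\begin{theorem}\label{B}
For every $t\in\RR$,
$$
\beta_M(t)=\max_{c\in\bd M}\beta_c(t)=\max_{c\in M}\beta_c(t),
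$$
and the upper limit defining $\beta_M(t)$ is a limit. Moreover, the function $c\mapsto\max\{\beta_c(t),t-1\}$ is continuous on $M$.
\end{theorem}

For example, the case $t=1$ says that the lengths of the equipotentials of $M$ have a well-defined growth exponent, namely the largest one that occurs for a connected quadratic Julia set.

The {\it universal spectrum} is $B(t):=\sup_E\beta_E(t)$, the supremum over all full continua. Experiments with quadratic Julia sets led Carleson and Jones \cite{CJ} to a conjectural value of $B(1)$, and Kraetzer \cite{K} to a conjectural formula for $B(t)$. A conjecture of Jones (see the survey \cite{BS}) asserts that the quadratic family does suffice, that is, $B(t)=\sup_{c\in M}\beta_c(t)$. By Theorem~\ref{B}, this is the same as saying that $M$ is an extremal continuum for every $t$. It is true at $t=2$, and also at $t=-2$, where the common value is $1$ by \cite{BVZ} and the recent proof of Brennan's conjecture \cite{O1}. Kraetzer's formula has recently been disproved \cite{O2}; see also \cite{BIPS}. These new results are not used below.

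We show that Jones's conjecture is false. The spectrum of $M$ just to the right of $t=-2$ is governed by the tip of the real slice, and can be computed:

\begin{theorem}\label{C}
As $s\searrow0$,
$$
\beta_M(-2+s)=1-s+4^{-(1+o(1))/s}.
$$
\end{theorem}

Polynomials of high degree do better:

\begin{theorem}\label{D}
There are real polynomials $f_s$ with connected filled Julia sets $K(f_s)$ such that, as $s\searrow0$,
$$
\beta_{K(f_s)}(-2+s)\geq1-s+2^{-(1+o(1))/s}.
$$
Consequently, there is an $s_0>0$ such that
$$
\max_{c\in M}\beta_c(t)=\beta_M(t)<B(t)\qquad\text{for all}\quad -2<t<-2+s_0.
$$
\end{theorem}

We also locate the two phase transitions of $\beta_M$:

\begin{corollary}\label{E}
One has $\beta_M(t)=|t|-1$ if $|t|\geq2$, and $\beta_M(t)>|t|-1$ if $|t|<2$.
\end{corollary}

The lower bound in Theorem~\ref{A} is obtained in \S\ref{sec:spec} by moving hyperbolic sets into the parameter plane, as Shishikura did for Hausdorff dimension \cite{Sh}. The main point is the upper bound, proved in \S\ref{sec:disks}. The obstacle is that the critical orbits of parameters near $c$ may return very close to $0$, and then they do not follow orbits of $Q_c$. We therefore iterate holomorphic disks instead of points, and estimate the $L^{2-t}$-norms of their derivatives. A disk with small image can be iterated for a long time at bounded cost. A disk with image of definite size can be subdivided according to the geometry of $K_c$. The subdivision is in the spirit of Yomdin \cite{Y}, whose method was applied to parameter spaces in \cite{DGV}. Separating the periods without expansion from the others is an idea we know from \cite{BCS}.

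Theorems~\ref{C} and~\ref{D} are proved in \S\ref{sec:tip} and \S\ref{sec:high} by applying transfer operators to explicit test functions. For related asymptotics of Hausdorff dimension at the tip, see \cite{DGM}.

\section{Background material}
\label{sec:bg}

We recall what is needed about conformal maps, pressure and the parameter plane. General references are \cite{DH1}, \cite{Mi}, \cite{Po} and \cite{PU}. We write $D_r$ for the disk $D(0,r)$, and the {\it double} of $D(x,\rho)$ means $D(x,2\rho)$. The constants implicit in $\lesssim$ and $\asymp$ may depend on $t$ and on other fixed data, but not on the number of iterates.

\subsection*{Integral means}

Let $G_E:=\log|\psi_E^{-1}|$ be the Green's function of $E$, extended by $0$ on $E$, and let $\delta_E(z):=\dist(z,E)$. By Koebe's theorem,
\begin{equation}\label{eqn:koebe}
\delta_E\asymp G_E/|\nabla G_E|
\end{equation}
on every bounded part of $\CC\sm E$. By Harnack's inequality, $G_E$ stays between $G_E(z)/2$ and $2G_E(z)$ on the disk $D(z,\delta_E(z)/3)$. Set
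$$
A_n(E):=\{2^{-n-1}<G_E\leq2^{-n}\},\qquad Z_n(E;U):=\int_{A_n(E)\cap U}\delta_E^{\,t-2}\,dA,
$$
and $Z_n(E):=Z_n(E;\CC)$. Suppose that $U'\Subset U$ or $U'=U=\CC$. If $n$ is large and $\log r\asymp2^{-n}$, then
\begin{equation}\label{eqn:IZ}
I_E(r,t;U')\lesssim2^{n(t-1)}Z_n(E;U),\qquad 2^{n(t-1)}Z_n(E;U')\lesssim I_E(r,t;U).
\end{equation}
Indeed, change variables by $\psi_E$ and use \eqref{eqn:koebe}. Along a radial segment on which $G_E\asymp2^{-n}$, the derivative $|\psi'_E|$ varies by a bounded factor, and the image of the segment has diameter tending uniformly to $0$. Note also that
\begin{equation}\label{eqn:big}
Z_n(E)\lesssim1\qquad\text{if}\quad t\geq2.
\end{equation}

\subsection*{Pressure}

Let $f$ be a polynomial of degree $d\geq2$ with connected filled Julia set $K=K(f)$. For $w\notin K$, put
$$
S_n(w):=\sum_{f^{\circ n}(z)=w}|(f^{\circ n})'(z)|^{-t},\qquad P_f(t):=\limsup_{n\to\infty}\frac1n\log S_n(w).
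$$
We may choose $\psi_K$ to conjugate $\zeta\mapsto\zeta^d$ to $f$. The $d^n$ points in the sum then correspond to equally spaced points of a circle of radius $r$, with $\log r\asymp d^{-n}$. At these points $|\psi_K'|\asymp d^n/|(f^{\circ n})'|$. The distortion theorem gives $I_K(r,t;\CC)\asymp d^{n(t-1)}S_n(w)$, locally uniformly in $w$. Hence the {\it pressure} $P_f(t)$ does not depend on $w$, and
\begin{equation}\label{eqn:bP}
\beta_K(t)=t-1+\frac{P_f(t)}{\log d}.
\end{equation}
For $f=Q_c$ we write $P_c(t)$ and $P_c^+(t):=\max\{P_c(t),0\}$. In this case $Z_n(K_c)\asymp S_n(w)$.

When $t=-\tau<0$, we have $S_n=L^n1$ for the operator
$$
L\varphi(w):=\sum_{f(z)=w}|f'(z)|^\tau\varphi(z).
$$

\begin{lemma}\label{test}
Let $\varphi\geq0$ be a continuous function on $K$ which is not identically zero, and let $\Lambda>0$.
\begin{enumerate}
\item[(i)] If $L\varphi\geq\Lambda\varphi$ on $K$, then $P_f(-\tau)\geq\log\Lambda$.
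\item[(ii)] If $L\varphi\leq\Lambda\varphi$ and $L1\lesssim\varphi$ on $K$, then $P_f(-\tau)\leq\log\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log S_n$ is subharmonic in $\CC$ and is at most $\tau\log|w|+O(1)$ near $\infty$. By the maximum principle,
$$
S_n(w)\leq e^{\tau G_K(w)}\max_KS_n\qquad\text{and}\qquad\max_KS_n\leq\max_{\{G_K=1\}}S_n\lesssim S_n(w)
$$
for fixed $w\notin K$. So $P_f(-\tau)$ is the growth rate of $\max_KL^n1$. Both claims now follow from the positivity of $L$.
\end{proof}

\subsection*{Hyperbolic sets}

By a {\it repeller} we mean a compact invariant subset of the Julia set on which $Q_c$ is expanding, open and topologically transitive.

\begin{theorem}\label{hyp}
For $c\in M$ and $t\in\RR$, the number $P_c(t)$ is the supremum, over all repellers $X$, of the topological pressure of the potential $-t\log|Q_c'|$ on $X$.
\end{theorem}

For $t\geq0$ this is the theorem of Przytycki, Rivera-Letelier and Smirnov \cite{PRS}. Their base point $w$ is any point outside a set of Hausdorff dimension zero, so it may be taken outside $K_c$. For $t<0$, $P_c(t)$ is the supremum of $h_\mu-t\chi_\mu$ over ergodic measures on the Julia set, where $h_\mu$ is the entropy and $\chi_\mu$ the Lyapunov exponent \cite{MS}. This supremum is positive, so by Ruelle's inequality only measures with $\chi_\mu>0$ matter. Such measures are approximated in entropy and exponent by repellers \cite[Theorem 11.6.1]{PU}. We use the theorem in the following form.

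\begin{corollary}\label{ifs}
Let $c\in M$ and $\kappa<P_c(t)$. There are a disk $\Delta$, an integer $N\geq1$, and distinct univalent branches $g_1,\dots,g_k$ of $Q_c^{-N}$, defined near $\ov\Delta$, such that $g_i(\ov\Delta)\subset\Delta$ and
$$
\sum_{i=1}^k\ \inf_{\Delta}|g_i'|^t>e^{N\kappa}.
$$
\end{corollary}

\begin{proof}
Choose a repeller $X$ with pressure greater than some $\kappa'>\kappa$, and a point $x\in X$. For small $\rho$, the inverse branches along $X$ are univalent on $D(x,2\rho)$, and on $\Delta:=D(x,\rho)$ they contract exponentially with bounded distortion. By transitivity, there are arbitrarily large $N$ for which the preimages $y\in X\cap D(x,\rho/2)$ of $x$ of order $N$ satisfy $\sum|(Q_c^{\circ N})'(y)|^{-t}>e^{N\kappa'}$. Take the corresponding branches.
\end{proof}

\subsection*{The parameter plane}

For $c\in\CC$, let $G_c$ be the Green's function of $K_c$. It is continuous in $(c,w)$, pluriharmonic where it is positive, and satisfies $G_c\circ Q_c=2G_c$. Since $K_c$ has capacity $1$ and lies in $\ov D_R$ for $R=\max\{2,|c|\}$,
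\begin{equation}\label{eqn:G}
|w|-R\leq e^{G_c(w)}\leq|w|+R.
\end{equation}
Put $p_n(c):=Q_c^{\circ n}(c)$. The Green's function of $M$ is
\begin{equation}\label{eqn:GM}
G_M(c)=G_c(c)=2^{-n}G_c(p_n(c)).
\end{equation}
The open set $\Omega:=\{(c,w):G_c(w)>0,\ \bd_wG_c(w)\neq0\}$ contains all pairs with $G_c(w)>G_c(0)$.

\begin{lemma}\label{par}
If $n$ is large and $(c,p_n(c))$ lies in a given compact subset of $\Omega$, then $G_M(c)\asymp2^{-n}$ and $\delta_M(c)\asymp1/|p_n'(c)|$.
\end{lemma}

\begin{proof}
The first claim is \eqref{eqn:GM}. Differentiating \eqref{eqn:GM} and using \eqref{eqn:koebe}, we get $1/\delta_M(c)\asymp|\bd_wG_c\cdot p_n'(c)+\bd_cG_c|$. Here $|\bd_wG_c|\asymp1$ and $|\bd_cG_c|\lesssim1$, while $\delta_M(c)\to0$ uniformly as $n\to\infty$.
\end{proof}

We need two more classical facts. First, the parabolic parameters form a dense subset of $\bd M$. Second, suppose that $\zeta(c)$ is a repelling periodic point depending holomorphically on $c$, and that $p_m(c_1)=\zeta(c_1)$. Then $c_1$ is a simple zero of $p_m-\zeta$. This is the transversality theorem of Douady and Hubbard (see \cite{DH2} and \cite{Ta}).

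\section{Iterating holomorphic disks}
\label{sec:disks}

Throughout this section we fix $c_0\in M$ and $t<2$, and write $P^+:=P^+_{c_0}(t)$. Given a disk $U\subset D_3$ centered at $c_0$, a {\it test pair} consists of two holomorphic maps
$$
\lambda:D_2\to U\qquad\text{and}\qquad\gamma:D_2\to D_{200}.
$$
Its iterates are the functions $\gamma_n(x):=Q_{\lambda(x)}^{\circ n}(\gamma(x))$, and we define
$$
V_n(\lambda,\gamma):=\int_{\{x\in D_1\,:\,|\gamma_n(x)|\leq5\}}|\gamma_n'|^{2-t}\,dA.
$$
Note that $|\gamma_n(x)|\leq5$ implies $|\gamma_j(x)|\leq5$ for all $j\leq n$.

\begin{theorem}\label{main}
For every $\ve>0$ there are a disk $U$ centered at $c_0$ and a constant $C$ such that $V_n(\lambda,\gamma)\leq Ce^{n(P^++\ve)}$ for all test pairs and all $n$.
\end{theorem}

The proof rests on two covering lemmas. The first one takes place in the dynamic plane of $Q:=Q_{c_0}$.

\begin{lemma}\label{cover}
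Let $m\geq200$ and $\ve>0$. For all large $N$, the set $X_N:=\{|Q^{\circ N}|\leq6\}$ can be covered by finitely many disks $D(z_i,r_i)$, with $r_i\leq1$, such that $|Q^{\circ N}|<100$ on each $D(z_i,mr_i)$ and
$$
\sum_ir_i^{\,t}\leq e^{N(P^++\ve)}.
$$
\end{lemma}

\begin{proof}
Write $G$ and $\delta$ for the Green's function of $K_{c_0}$ and the distance to $K_{c_0}$. Let $Y_N:=\{|Q^{\circ N}|\geq100\}$ and $\varrho(z):=\dist(z,Y_N)$. On $X_N$ we have $0<\varrho\leq106$. By \eqref{eqn:G}, $G\leq2^{-N}\log8$ on $X_N$, and $G\geq2^{-N}\log98$ on $Y_N$. As $\log98>2\log8$, Harnack's inequality gives
\begin{equation}\label{eqn:rho}
\delta(z)\leq3\varrho(z)\qquad\text{for}\quad z\in X_N.
\end{equation}
By Vitali's covering lemma, there are finitely many points $z_i\in X_N$ such that, with $\varrho_i:=\varrho(z_i)$ and $r_i:=\varrho_i/m$, the disks $D(z_i,r_i)$ cover $X_N$ and the disks $D(z_i,r_i/5)$ are disjoint. Only the sum remains to be estimated.

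Take $y\in Y_N$ with $|y-z_i|=\varrho_i$, and follow the external ray outward from $y$ until it first leaves $D(y,\varrho_i)$. On this arc $G$ is monotone and lies between $2^{-N}\log98$ and an absolute constant. By \eqref{eqn:koebe}, the length of the arc in the metric $|dz|/\delta(z)$ is $O(N)$. Its Euclidean length is at least $\varrho_i$. Together with \eqref{eqn:rho}, this yields a point $y_i$ on the arc such that
$$
|y_i-z_i|\leq2\varrho_i\qquad\text{and}\qquad\varrho_i/N\lesssim\delta(y_i)\leq5\varrho_i.
$$
Put $\Delta_i:=D(y_i,\delta(y_i)/3)$. Then
$$
r_i^{\,t}\lesssim N^{|t|}\int_{\Delta_i}\delta^{\,t-2}\,dA.
$$
If $z\in\Delta_i$, then $\delta(z)\lesssim r_i\lesssim N\delta(z)$ and $|z-z_i|\lesssim N\delta(z)$. Since the disks $D(z_i,r_i/5)$ are disjoint, $z$ belongs to $O(N^2)$ of the $\Delta_i$. Finally, on $\Delta_i$ the function $G$ lies between $2^{-N}$ and an absolute constant. Therefore
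$$
\sum_ir_i^{\,t}\lesssim N^{|t|+2}\Big(1+\sum_{n=0}^NZ_n(K_{c_0})\Big).
$$
The lemma follows because $Z_n(K_{c_0})$ has exponential growth rate $P_{c_0}(t)$.
\end{proof}

The second lemma pulls such a covering back by a map which is not close to a constant.

\begin{lemma}\label{pull}
For every $\eta>0$ there is an $m\geq200$ with the following properties. Let $\gamma:D_2\to D_{200}$ be holomorphic, with $\diam\gamma(D_{3/2})\geq\eta$.
\begin{enumerate}
\item[(i)] For $z\in\CC$ and $0<r\leq1$, the set $X:=\{x\in\ov D_1:|\gamma(x)-z|\leq r\}$ can be covered by at most $m$ disks of radius at least $r/5$, whose doubles lie in $D_2$ and are mapped by $\gamma$ into $D(z,mr)$.
\item[(ii)] For $0<\rho<1/4$, one has $|\gamma'|\geq\rho^m/m$ on $\ov D_1$, outside at most $m$ disks of radius $\rho$ whose doubles lie in $D_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may assume that $|z|\leq201$. The functions $\gamma-z$ and $\gamma'$ are then bounded on $D_{15/8}$ by an absolute constant, and each has modulus at least $\eta/4$ somewhere in $D_{3/2}$. So each of them can be written in the form
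\begin{equation}\label{eqn:fac}
h(x)\prod_{k=1}^\nu(x-a_k),\qquad\text{with}\quad\nu\leq C\quad\text{and}\quad C^{-1}\leq|h|\leq C\ \text{ on }D_{3/2},
\end{equation}
where $C=C(\eta)$. Indeed, let the $a_k$ be the zeros in $D_{7/4}$. Their number is bounded by Jensen's formula. The maximum principle bounds $|h|$ from above, and Harnack's inequality in $D_{7/4}$ then bounds it from below. Applied to $\gamma'$, this proves (ii).

For (i), apply \eqref{eqn:fac} to $\gamma-z$. For $x\in X$, put
$$
\ell(x):=\min\{1/20,\ r+\min_k|x-a_k|\},
$$
with $\ell(x)=1/20$ if $\nu=0$. The disk $D(x,8\ell(x))$ lies in $D_{3/2}$, and we claim that $|\gamma-z|\leq C'r$ on it, where $C'=C'(\eta)$. If $|x-a_k|\geq r$ for all $k$, then each factor of the product is at most $17$ times larger on this disk than at $x$, and the claim follows from \eqref{eqn:fac}. Otherwise $\ell(x)<2r$, and the claim follows from $|\gamma'|\leq400$ on $D_{3/2}$.

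It is now enough to cover $X$ by boundedly many disks $D(x,4\ell(x))$ with $x\in X$, since $4\ell(x)\geq r/5$. For the points with $\ell(x)=1/20$, use a maximal $1/20$-separated subset as centers. Group the other points according to the nearest zero $a_k$. In each group choose a point $x_k$ at which $\ell$ is at least half of its supremum on the group. Every $x$ in the group satisfies $|x-x_k|\leq\ell(x)+\ell(x_k)\leq3\ell(x_k)$, so one disk covers the group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\Lambda:=e^{P^++\ve}>1$. We will choose constants $N_1$, $\eta$, $N_2$ and the disk $U$, in this order. Let $V_n$ be the supremum of $V_n(\lambda,\gamma)$ over all test pairs. It is finite by Cauchy's estimate, because $2-t>0$.

Suppose that $0\leq N\leq n$, that the double of $D(x_0,\rho)$ lies in $D_2$, and that $|\gamma_N|<200$ on this double. Then $\lambda(x_0+\rho x)$ and $\gamma_N(x_0+\rho x)$ form a new test pair. A change of variables gives
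\begin{equation}\label{eqn:scale}
\int_{D(x_0,\rho)\cap\{|\gamma_n|\leq5\}}|\gamma_n'|^{2-t}\,dA\leq\rho^{\,t}\,V_{n-N}.
\end{equation}

Choose $N_1$ so that $81\cdot4^{-t}\leq\Lambda^{N_1}$. By uniform continuity, there is an $\eta>0$ such that, for all sufficiently small $U$, every test pair with $\diam\gamma(D_{3/2})<\eta$ satisfies $\diam\gamma_{N_1}(D_{3/2})<1$. Fix a test pair and let $n\geq\max\{N_1,N_2\}$. We may assume that the domain of integration in $V_n(\lambda,\gamma)$ is not empty. There are two cases.

\smallskip
{\it Case 1.} $\diam\gamma(D_{3/2})<\eta$. Then $|\gamma_{N_1}|<6$ on $D_{3/2}$. Cover $D_1$ by at most $81$ disks of radius $1/4$ with centers in $\ov D_1$. By \eqref{eqn:scale},
$$
V_n(\lambda,\gamma)\leq81\cdot4^{-t}\,V_{n-N_1}\leq\Lambda^{N_1}V_{n-N_1}.
$$

{\it Case 2.} $\diam\gamma(D_{3/2})\geq\eta$. Let $m=m(\eta)$ be given by Lemma~\ref{pull}. Take the disks $D(z_i,r_i)$ of Lemma~\ref{cover} for this $m$, with $\ve/2$ in place of $\ve$ and with $N=N_2$ large. Let $U$ be so small that $|Q_c^{\circ N_2}-Q^{\circ N_2}|<1$ on $D_{200}$ for all $c\in U$. Then $\gamma$ maps the domain of integration into $X_{N_2}$. By Lemma~\ref{pull}(i), this domain is covered by disks $D(x_{ij},\rho_{ij})$, at most $m$ of them for each $i$, whose doubles are mapped by $\gamma$ into $D(z_i,mr_i)$. On these doubles $|\gamma_{N_2}|<101$, so \eqref{eqn:scale} applies with $N=N_2$.

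If $t\leq0$, then $\rho_{ij}\geq r_i/5$ gives $\rho_{ij}^{\,t}\leq5^{-t}r_i^{\,t}$.

If $t>0$, fix $\rho<1/4$ with $m\rho^{\,t}\leq1/2$. By \eqref{eqn:scale} with $N=0$, the exceptional disks of Lemma~\ref{pull}(ii) contribute at most $V_n/2$ to the integral. To cover the rest, we need only those disks $D(x_{ij},\rho_{ij})$ which contain a point where $|\gamma'|\geq\rho^m/m$. At such a point Cauchy's estimate gives $|\gamma'|\leq mr_i/\rho_{ij}$. Hence $\rho_{ij}\leq m^2\rho^{-m}r_i$.

For either sign of $t$, there is thus a constant $C'$, depending only on $\eta$ and $t$, such that
$$
V_n(\lambda,\gamma)\leq\tfrac12V_n+C'e^{N_2(P^++\ve/2)}V_{n-N_2}\leq\tfrac12V_n+\tfrac12\Lambda^{N_2}V_{n-N_2},
$$
provided that $N_2$ was chosen large enough.

\smallskip
Taking the supremum over all test pairs, and using $V_n<\infty$, we obtain
$$
V_n\leq\max\{\Lambda^{N_1}V_{n-N_1},\ \Lambda^{N_2}V_{n-N_2}\}.
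$$
By induction, $\Lambda^{-n}V_n$ is bounded.
\end{proof}

We apply the theorem to a disk of critical values, and to a disk in a single dynamic plane.

\begin{corollary}\label{upper}
For $c_0\in M$, $t\in\RR$ and $\ve>0$, there is a neighborhood $U$ of $c_0$ such that
$$
\beta_M(t;U)\leq t-1+\frac{P^+_{c_0}(t)+\ve}{\log2},\qquad\text{and}\qquad P_c(t)\leq P_{c_0}^+(t)+\ve\quad\text{for}\ c\in U\cap M.
$$
\end{corollary}

\begin{proof}
For $t\geq2$ this follows from \eqref{eqn:IZ} and \eqref{eqn:big}. Let $t<2$, and let $D(c_0,2\rho)$ be the disk given by Theorem~\ref{main}. Take $\lambda(x)=\gamma(x)=c_0+\rho x$, so that $\gamma_n=p_n\circ\lambda$. If $n$ is large and $c\in A_n(M)$, then $|c|\leq2.1$, $G_c(0)\leq1/4$ and $1/2<G_c(p_n(c))\leq1$. Hence $|p_n(c)|\leq5$ by \eqref{eqn:G}, and Lemma~\ref{par} applies. Therefore
$$
Z_n(M;D(c_0,\rho))\lesssim V_n(\lambda,\gamma)\lesssim e^{n(P^++\ve)}.
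$$
By \eqref{eqn:IZ}, the first inequality holds for $U=D(c_0,\rho/2)$.

For the second, take $\lambda\equiv c$ and $\gamma(x)=5x$. On $A_n(K_c)$ we have $|z|<5$, $|Q_c^{\circ n}(z)|\leq5$ and $\delta_{K_c}\asymp1/|(Q_c^{\circ n})'|$. So $Z_n(K_c)\lesssim V_n(\lambda,\gamma)$.
\end{proof}

\section{The spectrum of $M$}
\label{sec:spec}

The opposite inequalities come from the inverse branches of Corollary~\ref{ifs}.

\begin{lemma}\label{lower}
Let $c_0\in M$ and $\kappa<P_{c_0}(t)$.
\begin{enumerate}
\item[(i)] $P_c(t)\geq\kappa$ for all $c\in M$ close to $c_0$.
\item[(ii)] If $c_0\in\bd M$, then for every open neighborhood $U$ of $c_0$,
$$
\liminf_{r\searrow1}\frac{\log I_M(r,t;U)}{-\log(r-1)}\geq t-1+\frac{\kappa}{\log2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Delta$, $N$ and $g_1,\dots,g_k$ from Corollary~\ref{ifs}. For $c$ in a small disk $U_0\Subset U$ around $c_0$, these maps continue to branches $g_{i,c}$ of $Q_c^{-N}$. They depend holomorphically on $c$ and send $\Delta$ into a fixed compact subset of $\Delta$. Being distinct branches, they have disjoint images. If $U_0$ is small, the numbers $b_i:=\inf\{|g_{i,c}'(w)|^t:c\in U_0,\ w\in\Delta\}$ satisfy
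$$
\sum_ib_i>e^{N\kappa}.
$$
The fixed point $\zeta(c)\in\Delta$ of $g_{1,c}$ is a repelling periodic point of $Q_c$. So $\Delta$ contains a closed disk $W$ disjoint from $K_{c_0}$. After shrinking $U_0$, we have $\ov U_0\times W\subset\Omega$.

For a word $\ii=i_1\cdots i_\ell$, put $g_{\ii,c}:=g_{i_1,c}\circ\cdots\circ g_{i_\ell,c}$. If $c\in U_0\cap M$ and $w\in W$, the points $g_{\ii,c}(w)$ show that $S_{\ell N}(w)\geq e^{\ell N\kappa}$. This proves (i).

Now let $c_0\in\bd M$. The sequence $\{p_n\}$ is not normal in $U_0$, so by Montel's theorem it cannot avoid both $\zeta(c)$ and $-\zeta(c)$. These two points have the same image under $Q_c$. Hence $p_m(c_1)=\zeta(c_1)$ for some $m$ and some $c_1\in U_0$. By transversality, there is a disk $U_1\Subset U_0$ around $c_1$ such that $p_m-\zeta$ has no other zero in $\ov U_1$, and its derivative does not vanish on $\ov U_1$.

As $j\to\infty$, the iterates $g_{1,c}^{\circ j}(w)$ converge to $\zeta(c)$ uniformly on $U_0\times\Delta$. Fix a large $j$. By Rouch\'e's theorem, for every word $\ii$ and every $w\in\Delta$, the equation
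\begin{equation}\label{eqn:solve}
p_m(c)=g_{1,c}^{\circ j}\circ g_{\ii,c}(w)
\end{equation}
has exactly one solution $c=c_\ii(w)$ in $U_1$. By Cauchy's estimate, the $c$-derivative of the right side is close to $\zeta'(c)$ on $U_1$, uniformly in $\ii$ and $w$. So $c_\ii$ is holomorphic, and implicit differentiation gives $|c_\ii'(w)|\asymp|g'_{\ii,c}(w)|$ for $w\in W$, where $c=c_\ii(w)$. Thus
$$
|c_\ii'|^t\gtrsim b_{i_1}\cdots b_{i_\ell}\qquad\text{on}\ W.
$$

Put $n:=m+(j+\ell)N$. By \eqref{eqn:solve}, $p_n\circ c_\ii$ is the identity, so $c_\ii$ is univalent. The images $c_\ii(W)$ of distinct words of length $\ell$ are disjoint. Indeed, a parameter $c$ in such an image determines $w=p_n(c)$, then $g_{\ii,c}(w)$, and therefore $\ii$. On $c_\ii(W)$, Lemma~\ref{par} gives $G_M\asymp2^{-n}$ and $\delta_M\asymp1/|p_n'|=|c_\ii'|$. It follows that
$$
\int_{\bigcup_\ii c_\ii(W)}\delta_M^{\,t-2}\,dA\asymp\sum_\ii\int_W|c_\ii'|^t\,dA\gtrsim\Big(\sum_ib_i\Big)^\ell\gtrsim e^{n\kappa}.
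$$
The domain on the left lies in $U_0$, and in the union of the annuli $A_{n'}(M)$ with $|n'-n|$ bounded. By \eqref{eqn:IZ}, $I_M(r,t;U)\gtrsim2^{n(t-1)}e^{n\kappa}$ whenever $\log r\asymp2^{-n}$. Since $n$ runs through an arithmetic progression, this covers all $r$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By \eqref{eqn:bP}, the right side of the asserted equality is $t-1+P_c^+(t)/\log2$. The upper bound is Corollary~\ref{upper}. Lemma~\ref{lower}(ii) gives the lower bound with $P_c(t)$ in place of $P_c^+(t)$, even for the lower limit.

Every disk $D(c,\ve)$ also contains a parabolic parameter $c'$. A point on a ray landing at the parabolic cycle has a backward orbit converging to that cycle. The logarithm of the derivative along this orbit is $o(n)$, so
\begin{equation}\label{eqn:parab}
P_{c'}(t)\geq0.
\end{equation}
Lemma~\ref{lower}(ii), applied to $c'$, now supplies the lower bound $t-1$.
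\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Corollary~\ref{upper} and Lemma~\ref{lower}(i), $P_c^+(t)$ is a continuous function of $c\in M$. Let $P^*$ be its maximum on $\bd M$. In view of \eqref{eqn:parab}, $P^*$ is also the maximum of $P_c(t)$ on $\bd M$.

Finitely many of the neighborhoods in Corollary~\ref{upper} cover $\bd M$, and their union contains all equipotentials close to $M$. Hence $\beta_M(t)\leq t-1+P^*/\log2$. Lemma~\ref{lower}(ii) gives the opposite inequality for the lower limit.

It remains to show that $P_c(t)\leq P^*$ when $c$ lies in a component $H$ of the interior of $M$. Let $u_n(c):=n^{-1}\log S_n(10)$, computed for $Q_c$. For $c$ in a neighborhood of $M$, the preimages of $10$ of order $n$ are simple and move holomorphically. So $u_n$ is continuous and subharmonic there. For $c\in M$, all inverse branches are univalent on $D(10,1)$ and take values in $D_{11}$. By Koebe's theorem, the derivatives in the sum $S_n(10)$ are bounded below by an absolute constant. They are also at most $20^n$. Thus the $u_n$ are uniformly bounded above on $M$. If $\mu$ denotes the harmonic measure of $H$ seen from $c$, Fatou's lemma gives
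$$
P_c(t)\leq\limsup_{n\to\infty}\int_{\bd H}u_n\,d\mu\leq\int_{\bd H}P_{c'}(t)\,d\mu(c')\leq P^*.\qedhere
$$
\end{proof}

\begin{remark}
The term $t-1$ cannot be omitted from Theorem~\ref{A}. For instance, $K_{-2}=[-2,2]$ has spectrum $\max\{0,-t-1\}$, so the local spectrum of $M$ at its tip is $\max\{0,|t|-1\}$. On the other hand, every spectrum is non-negative by Jensen's inequality. So for $t\leq1$ the term plays no role, and $\beta_c(t)$ itself is continuous on $M$.
\end{remark}

\section{The tip of the real slice}
\label{sec:tip}

In this section $t=-\tau<0$ and $\sigma:=\tau/2$. For $c\in M$ and $z\in K_c$, we write
$$
w:=Q_c(z),\qquad x:=\frac{|z-c|}4,\qquad y:=\frac{|z+c|}4.
$$
We use test functions of the form $\varphi(w)=|w-c|^\sigma g(w)$, where $g$ is positive and continuous. Since $|Q_c'(z)|^\tau=2^\tau|w-c|^\sigma$, we have $L1\lesssim\varphi$ and
\begin{equation}\label{eqn:T}
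L\varphi(w)=4^\tau\,\frac{T(z)}{g(w)}\,\varphi(w),\qquad\text{where}\quad T(z):=x^\sigma g(z)+y^\sigma g(-z).
\end{equation}
By Lemma~\ref{test}, bounds on $T(z)/g(w)$ give bounds on $P_c(-\tau)-\tau\log4$.

The inequality $P_c(-2)\leq2\log4$ is due to Bara\'nski, Volberg and Zdunik \cite{BVZ}, and we follow their idea of enclosing $K_c$ in an ellipse with foci $\pm c$. We will need the case of equality. Put
$$
m=m(c):=\max_{z\in K_c}\big(|z-c|+|z+c|\big).
$$

\begin{lemma}\label{ellipse}
For every $c\in M$,
\begin{equation}\label{eqn:m}
m^2/2\leq m+|c|^2+|c^2+2c|\leq2m.
\end{equation}
In particular $m\leq4$. Equality holds only for $c=-2$.
\end{lemma}

\begin{proof}
Let $c_2:=c^2+c\in K_c$. For $z\in K_c$, the parallelogram law gives
\begin{align*}
\tfrac12\big(|z-c|+|z+c|\big)^2&=|z|^2+|c|^2+|z^2-c^2|=|w-c|+|c_2-c|+|w-c_2|\\
&\leq\big(|w-c|+|w+c|\big)+\big(|c_2-c|+|c_2+c|\big).
\end{align*}
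Both brackets on the right are at most $m$, which proves \eqref{eqn:m}.

Suppose that $m=4$ and $c\neq-2$. Then $0<|c|<2$. Let $X$ be the set of points of $K_c$ on the ellipse $|z-c|+|z+c|=4$. For $z\in X$ all the above inequalities are equalities. So $w$ and $c_2$ belong to $X$, and the focus $-c$ lies on the chord joining them. This determines $w=w_0\neq c_2$ independently of $z$. Taking $z=w_0$ and $z=c_2$, we see that $w_0$ is a fixed point and that $c_2=-w_0$. The chord therefore passes through the center and a focus, so it is the major axis and $|w_0|=2$. But then $4=|w_0^2|=|w_0-c|\leq2+|c|<4$, a contradiction.
\end{proof}

Taking $g\equiv1$ in \eqref{eqn:T} and using $x+y\leq m/4$, we obtain
\begin{equation}\label{eqn:crude}
P_c(-\tau)-\tau\log4\leq\sigma\log(m/4)+\max\{1-\sigma,0\}\log2.
\end{equation}

From now on, let $\tau=2-s$ with $s>0$ small, so that $\sigma=1-s/2$. Let $c=-2+v\in M$ be close to $-2$, and let $\zeta=2-v/3+O(v^2)$ be the fixed point near $2$. The relevant small parameter is
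$$
\eta:=|\zeta+c|/4=(1+o(1))\,|v|/6.
$$
By Tan Lei's theorem \cite{Ta}, $M$ is asymptotically similar at $-2$ to the segment $K_{-2}$, so $\arg v\to0$ as $c\to-2$ in $M$. Hence $|c|^2+|c^2+2c|=4-(2+o(1))|v|$, and \eqref{eqn:m} gives
\begin{equation}\label{eqn:xy}
x+y\leq1-(1-o(1))\,\eta.
\end{equation}

Our functions $g$ will depend only on $u(z):=|z-\zeta|/4$, which is at most $1$ on $K_c$. Put $a:=u(z)$ and $b:=u(-z)$. Since $T$ is even, we may always assume that $a\leq b$. The identity $w-\zeta=z^2-\zeta^2$ and the triangle inequality give
\begin{equation}\label{eqn:ab}
u(w)=4ab,\qquad|y-a|\leq\eta,\qquad|x-b|\leq\eta,\qquad|a+b-1|\leq2\eta.
\end{equation}
In particular, $a\leq1/2+\eta$ and $b\geq1/2-\eta$. Finally, we use the concave function
$$
F(u):=u^\sigma-u,\qquad\text{which satisfies}\quad0\leq F(u)\leq s(1-u)\quad\text{on}\ [0,1].
$$

\begin{lemma}\label{tipup}
Let $0<\ve<1/4$ and $q:=(1+2\ve)/(2-\ve)$. For all sufficiently small $s$ and all $c\in M$,
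$$
P_c(-\tau)\leq\tau\log4+2q^{2/s-1}.
$$
\end{lemma}

\begin{proof}
The set of pairs $(c,z)$ with $c\in M$ and $z\in K_c$ is compact, so $m(c)$ is upper semicontinuous. By Lemma~\ref{ellipse}, $m$ is bounded away from $4$ outside any neighborhood of $-2$. There \eqref{eqn:crude} gives $P_c(-\tau)\leq\tau\log4$ for small $s$. We may thus assume that $c$ is close to $-2$ and that $s$ is small, both in terms of $\ve$. Take
$$
g:=1+2F(u)+\ve u.
$$

The function $F(u)+su$ is increasing and concave on $[0,1]$ and vanishes at $0$, so it is subadditive. Hence $F(y)\leq F(a)+F(\eta)+s(a+\eta)$. Also $F(x)\leq s(1-x)\leq s(a+3\eta)$. Together with \eqref{eqn:xy}, this gives
$$
x^\sigma+y^\sigma=x+y+F(x)+F(y)\leq1-(2-\ve)\eta+\eta^\sigma+F(a)+2sa.
$$
Since $x\leq1$ and $y^\sigma\leq a^\sigma+\eta^\sigma$, the other terms of $T(z)$ satisfy
\begin{align*}
x^\sigma\big(2F(a)+\ve a\big)&\leq2F(a)+\ve a,\\
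y^\sigma\big(2F(b)+\ve b\big)&\leq\big(a+F(a)+\eta^\sigma\big)(2s+\ve b)\leq\ve ab+2sa+2\ve\big(F(a)+\eta^\sigma\big).
\end{align*}
Adding up, and writing $\Theta:=(1+2\ve)\eta^\sigma-(2-\ve)\eta$, we get
$$
T(z)\leq1+\Theta+3.5\,F(a)+\ve a(1+b)+4sa.
$$

On the other hand, $k:=4b$ lies in $[1.9,4]$, so
$$
F(ka)=k^\sigma F(a)-(k-k^\sigma)a\geq1.8\,F(a)-3sa.
$$
Therefore $g(w)\geq1+3.6\,F(a)+4\ve ab-6sa$. For small $s$ we have $\ve(3b-1)\geq10s$, and it follows that $T(z)\leq g(w)+\Theta$. As $g\geq1$, Lemma~\ref{test}(ii) yields
$$
P_c(-\tau)\leq\tau\log4+\max\{\Theta,0\}.
$$
If $\Theta>0$, then $\eta^{s/2}<q$, and so $\Theta\leq2\eta^\sigma\leq2q^{2/s-1}$.
\end{proof}

\begin{lemma}\label{tiplow}
Let $2<\omega<3$. For all sufficiently small $s$, there is a real $c\in M$ with
$$
P_c(-\tau)\geq\tau\log4+\tfrac13(\omega-2)\,\omega^{-2/s}.
$$
\end{lemma}

\begin{proof}
Choose $v>0$ so that $\eta=\omega^{-2/s}$. Then $\eta^\sigma=\omega\eta$ and $\eta/s\to0$ as $s\to0$. Take
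$$
g:=1-h(u),\qquad\text{where}\quad h(u):=\min\{u,100\eta\}^\sigma\leq300\eta.
$$
Since $x\leq1$,
$$
T(z)\geq x^\sigma+y^\sigma-h(a)-300\,\eta\,y^\sigma.
$$
We claim that $T(z)\geq g(w)+(\omega-2)\eta/2$ for small $s$. As $g\leq1$, the lemma then follows from Lemma~\ref{test}(i).

\smallskip
{\it Case 1.} $a\leq25\eta$. Here $b$ is close to $1$, so $h(4ab)=(4ab)^\sigma\geq3a^\sigma$. Next, $|\zeta-c|/4=\zeta^2/4=1-(2+o(1))\eta$, whence
$$
x^\sigma\geq x\geq1-(2+o(1))\eta-a^\sigma.
$$
Also $y^\sigma\geq\eta^\sigma-a^\sigma$ and $\eta y^\sigma=O(\eta^2)$. Thus
$$
T(z)\geq1-3a^\sigma+(\omega-2-o(1))\eta\geq g(w)+(\omega-2-o(1))\eta.
$$

{\it Case 2.} $a>25\eta$. Here $24\eta\leq y\leq0.6$. By concavity,
$$
F(y)\geq\min\{F(24\eta),F(0.6)\}\geq20\eta.
$$
Moreover $F(y)=y^\sigma(1-y^{s/2})\geq sy^\sigma/5$, so $300\,\eta\,y^\sigma\leq F(y)/2$. Finally, $x+y\geq|c|/2\geq1-4\eta$ and $h(a)\leq h(4ab)$. Thus
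$$
T(z)\geq x+y+\tfrac12F(y)-h(4ab)\geq g(w)+6\eta.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{B} and \eqref{eqn:bP},
\begin{equation}\label{eqn:excess}
\beta_M(-\tau)=\tau-1+\frac{1}{\log2}\,\max_{c\in M}\big(P_c(-\tau)-\tau\log4\big).
\end{equation}
Now let $\ve\to0$ in Lemma~\ref{tipup}, so that $q\to1/2$, and let $\omega\to2$ in Lemma~\ref{tiplow}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
For $\tau\geq2$, the maximum in \eqref{eqn:excess} is at most $0$ by \eqref{eqn:crude}. It equals $0$ because $\beta_{-2}(-\tau)=\tau-1$. So the convex function $\beta_M(t)+t+1$ vanishes for $t\leq-2$. By Theorem~\ref{C} it is positive just to the right of $-2$, hence for all $t>-2$. This settles the case $t\leq0$.

For $t\geq2$, use \eqref{eqn:IZ}, \eqref{eqn:big} and Theorem~\ref{A}. For $0<t<2$, Shishikura \cite{Sh} found parameters $c\in\bd M$ with a repeller of Hausdorff dimension greater than $t$. By Bowen's formula and Theorem~\ref{hyp}, $P_c(t)>0$ for these parameters. Hence $\beta_M(t)>t-1$.
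\end{proof}

\section{Polynomials of higher degree}
\label{sec:high}

The Julia sets of Lemma~\ref{tiplow} are close to a segment with short slits attached, and there are only a few slits of significant size at each scale. Adding short slits near a tip is the mechanism of the dandelion construction of Carleson and Makarov \cite{CM}. In high degree there is room for many more of them.

Let $T_d$ be the Chebyshev polynomial, $T_d(\cos x)=\cos dx$. Fix $0<a<1/2$, and for odd $d\geq3$ consider the odd polynomial
$$
f:=(1-a)\,T_d+a\,T_{d-2}.
$$
With $\mu(x):=1-a+ae^{-2ix}$, we have
\begin{equation}\label{eqn:f}
f(\cos x)=\tfrac12\big(e^{idx}\mu(x)+e^{-idx}\mu(-x)\big),
\end{equation}
and $|\mu(x)|^2=1-4a(1-a)\sin^2x$ for real $x$.

The polynomial $f$ maps $[-1,1]$ into itself and has alternating signs at the points $\cos(k\pi/d)$, $0\leq k\leq d$. So all its zeros, and therefore all its critical points, lie in $[-1,1]$. It follows that $K=K(f)$ is connected. Formula \eqref{eqn:f} shows that $K$ lies in any given neighborhood of $[-1,1]$ when $d$ is large. We also have
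\begin{equation}\label{eqn:mult}
f(1)=1,\qquad f'(1)=(1-a)d^2+a(d-2)^2\geq d^2(1-4a/d).
\end{equation}
As $d\to\infty$, locally uniformly in $\xi\in\CC$,
\begin{equation}\label{eqn:lim}
f(\cos(\xi/d))\to\cos\xi,\qquad d^{-2}f'(\cos(\xi/d))\to\frac{\sin\xi}{\xi}.
\end{equation}

\begin{lemma}\label{bulk}
If $d\to\infty$ and $w\to1$, then $w$ has at least $(1-o(1))\,d$ distinct preimages under $f$ at which $|f'|=\big(2\sqrt{a(1-a)}+o(1)\big)\,d$.
\end{lemma}

\begin{proof}
Fix a compact interval $J\subset\,]0,\pi[$ of length $|J|$. The phase $dx+\arg\mu(x)$ has derivative $d+O(1)$. So it belongs to $2\pi\ZZ$ at $d|J|/(2\pi)+O(1)$ points $x_0\in J$, spaced $(2\pi+o(1))/d$ apart. At such a point put $A:=|\mu(x_0)|$, which lies in a fixed compact subset of $]0,1[$. By \eqref{eqn:f},
$$
f(\cos(x_0+\xi/d))=A\cos\xi+O(1/d)
$$
for bounded $\xi$, uniformly in $x_0$. The equation $A\cos\xi=1$ has two simple solutions on the imaginary axis. At both of them
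$$
|A\sin\xi|=\sqrt{1-A^2}=2\sqrt{a(1-a)}\,\sin x_0.
$$
By Hurwitz's theorem, they give two preimages of $w$, and by the chain rule $|f'|$ has the stated size at these points. The preimages so obtained are all distinct, and there are $d|J|/\pi+O(1)$ of them. Now let $J$ exhaust $]0,\pi[$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Fix $\omega>2$, and choose $a$ and $\ve$ in $]0,1/2[$ so small that
\begin{equation}\label{eqn:choice}
(1-\ve)(1-a)\,\omega>2.
\end{equation}
Let $\tau=2-s$, and let $d$ be an odd integer near $\omega^{1/s}$, so that $d^s\to\omega$ as $s\to0$. Put
$$
u(w):=\min\{|w-1|,|w+1|,1\},\qquad\varphi:=1-\ve\sqrt u,\qquad\widetilde L:=d^{-2\tau}L.
$$
We will find a constant $\kappa>0$ such that, for all small $s$,
\begin{equation}\label{eqn:goal}
\widetilde L\varphi\geq\varphi+\kappa/d\qquad\text{on}\ K.
\end{equation}
Both sides are even, so we only consider points $w\in K$ with $\operatorname{Re}w\geq0$.

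By \eqref{eqn:lim}, the rescaled maps $v\mapsto f(1-v/(2d^2))$ converge to $\cos\sqrt v$, which is univalent near $0$. So there are constants $0<u_0<1$ and $C$, independent of $d$, with the following property. If $u=u(w)<u_0$, then $w$ has a preimage $z_0$ with
$$
|z_0-1|\leq Cu/d^2\qquad\text{and}\qquad|f'(z_0)|\geq(1-Cu)f'(1).
$$
By \eqref{eqn:mult}, the contribution of $z_0$ to $\widetilde L\varphi(w)$ is at least $1-8a/d-2Cu-\sqrt{Cu}/d$. After decreasing $u_0$, and for large $d$, this contribution is at least
\begin{equation}\label{eqn:z0}
\varphi(w)-\frac{8a}d+\frac{\ve\sqrt u}2.
\end{equation}
We distinguish three cases.

\smallskip
{\it Case 1.} $\sqrt u<10/(\ve d)$. Then Lemma~\ref{bulk} applies. The preimages it provides are different from $z_0$, and $\varphi\geq1-\ve$ at each of them. Since $d\cdot d^{-\tau}=(\omega+o(1))/d$, they contribute at least $\big(4a(1-a)(1-\ve)\omega-o(1)\big)/d$ in total. Adding \eqref{eqn:z0}, we get
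$$
\widetilde L\varphi(w)\geq\varphi(w)+\frac{4a}d\big((1-\ve)(1-a)\,\omega-2-o(1)\big).
$$
This gives \eqref{eqn:goal}, by \eqref{eqn:choice}.

{\it Case 2.} $\sqrt u\geq10/(\ve d)$ and $u<u_0$. Then \eqref{eqn:z0} is already at least $\varphi(w)+1/d$.

{\it Case 3.} $u\geq u_0$. Then $w=\cos x+o(1)$, with $x$ in a fixed compact subset of $]0,\pi[$. For $j\in\ZZ$, put $\xi_j:=x+\pi j$. By \eqref{eqn:lim} and Hurwitz's theorem, for each fixed $j$ the point $w$ has a preimage of the form $(-1)^j\cos((\xi_j+o(1))/d)$. These preimages are distinct. At the $j$-th one, $\varphi=1-o(1)$ and $d^{-2}|f'|=|\sin x/\xi_j|+o(1)$. Since $\tau\to2$ and
$$
\sum_{j\in\ZZ}\frac{\sin^2x}{(x+\pi j)^2}=1
$$
with uniform convergence, we get $\widetilde L\varphi(w)\geq1-o(1)$. On the other hand, $\varphi(w)\leq1-\ve\sqrt{u_0}$.

\smallskip
This proves \eqref{eqn:goal}. As $\varphi\leq1$, Lemma~\ref{test}(i) gives $P_f(-\tau)\geq2\tau\log d+\log(1+\kappa/d)$. By \eqref{eqn:bP},
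$$
\beta_{K(f)}(-2+s)\geq1-s+\frac{\log(1+\kappa/d)}{\log d}=1-s+\omega^{-(1+o(1))/s}.
$$
Letting $\omega$ tend to $2$ sufficiently slowly as $s\to0$, we obtain the polynomials $f_s$. The last assertion of the theorem follows by comparison with Theorems~\ref{B} and~\ref{C}.
\end{proof}

\begin{remark}
Our proof that $\beta_M(t)<B(t)$ applies only to $t$ slightly larger than $-2$. We do not know whether the inequality holds for all $0<|t|<2$, and in particular at $t=1$, the case considered by Carleson and Jones. By Theorem~\ref{B}, equality at a given $t$ would mean that a single quadratic Julia set, with $c\in\bd M$, is extremal among all continua.
\end{remark}

\end{document}
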